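\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\k{\Bbbk}
\def\1{\mathbf{1}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\AA{\mathbb{A}}
\def\CC{\mathcal{C}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\Y{\mathcal{Y}}
\def\TT{\mathcal{T}}
\def\fs{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\def\fu{\mathfrak{u}}
\def\fm{\mathfrak{m}}
\def\bc{\mathbf{c}}
\def\orho{\overline{\rho}}
\def\inv{^{-1}}
\def\du{^{\vee}}
\newcommand\mtx[1]{\left[\begin{smallmatrix}#1\end{smallmatrix}\right]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\chr}{char}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
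\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmI}{Theorem I}
\newtheorem*{thmII}{Theorem II}
\newtheorem*{lemA}{Lemma A}
\numberwithin{equation}{section}

\title{Congruence property in logarithmic conformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The congruence property is extended to modular tensor categories that need not be semisimple. In characteristic zero, the associated representations of $SL_2(\Z)$ are direct sums of tensor products of congruence representations with symmetric powers of the standard representation. In positive characteristic their kernels are congruence subgroups. It follows that the trace functions of any simple, self dual, $C_2$-cofinite vertex operator algebra, rational or not, are sums of quasimodular forms on an explicit congruence subgroup. A Galois symmetry and the congruence conjecture for the Higman ideal are also obtained.
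\end{abstract}

\maketitle

\section*{Introduction}

The trace functions of a rational, $C_2$-cofinite vertex operator algebra span a representation of $SL_2(\Z)$ \cite{Z}, whose kernel was long expected to be a congruence subgroup. Following \cite{Ba,SZ,NS}, Dong, Lin and Ng \cite{DLN} proved this for self dual algebras. They deduced it from the congruence property of all modular representations of semisimple modular categories in characteristic zero. For characters of rational algebras, another proof comes from the unbounded denominators theorem \cite{CDT}.

Both representations exist without semisimplicity. For vertex operator algebras this is due to Miyamoto \cite{Mi}. For categories it is due to Lyubashenko \cite{Ly}, and the action extends to Hochschild cohomology \cite{LMSS}. The Dehn twist may now have infinite order, so the congruence property has to be reformulated. Kerler \cite{Ke} conjectured that the center of the small quantum group of $\mathfrak{sl}_2$ is the sum of a finite representation and the tensor product of another one with $\C^2$. Decompositions of this kind are proved in \cite{FGST,Fa,CKWZ}, and in \cite{FGST} the action is also written as a product of two commuting actions. For a general category, Chang, Kolt, Wang and Zhang \cite[Conj.~5.3.4]{CKWZ} conjectured the congruence property for one subrepresentation, the Higman ideal. Chang, Qi and Wang \cite{CQW} recently verified this for simply-laced small quantum groups, under mild restrictions on the root of unity.

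In this paper we treat the whole representation, for every modular category. Let $V=\bigoplus_{k\ge0}V_k$ be a $C_2$-cofinite vertex operator algebra of central charge $\bc$. Its irreducible modules $M^i$ have lowest weights $\lambda_i$ and trace functions
\[
Z_i(v,\tau)=\tr_{M^i}o(v)q^{L(0)-\bc/24},\qquad q=e^{2\pi i\tau}.
\]
We write $V=\bigoplus V_{[k]}$ for Zhu's second grading. Our first main theorem removes rationality from \cite[Theorem I]{DLN}.

\begin{thmI}
Let $V$ be simple, self dual and $C_2$-cofinite. Let $n$ be the least positive integer with $n(\lambda_i-\bc/24)\in\Z$ for all $i$. Let $r\ge0$ be least such that the $(r+1)$-st power of the nilpotent part of $L(0)$ vanishes on all $V$-modules. Then:
\begin{enumerate}
\item[(i)] The representation of $SL_2(\Z)$ on the genus one conformal blocks of $V$ is isomorphic to $\bigoplus_{m=0}^rE_m\otimes\Sym^m(\C^2)$, where $E_r\neq0$ and the kernel of $\bigoplus_mE_m$ is a congruence subgroup of level $n$.
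\item[(ii)] For $v\in V_{[k]}$ we have $Z_i(v,\tau)=f_0(\tau)+\dots+f_r(\tau)$, where $f_m$ is a weakly holomorphic quasimodular form on $\Gamma(n)$ of weight $k+m$ and depth at most $m$.
\end{enumerate}
\end{thmI}

If $V$ is rational, then $r=0$ and this is the theorem of \cite{DLN}.

We turn to a modular category $\CC$, not necessarily semisimple, with twist $\theta$ and coend $L$. The group $SL_2(\Z)$ acts projectively on each space $H^j=\Ext^j(\1,L)$, with $\ft=\mtx{1&1\\0&1}$ acting through $\theta$. The space $H^0$ is isomorphic to $\End(\id_\CC)$, and in the semisimple case the action on it is given by the usual $S$ and $T$-matrices. A linear lifting of the action is called a \emph{modular representation}. For an object $X$ and a simple object $Y$, let $s_X(Y)$ be the scalar by which a loop colored by $X$ acts on $Y$. In the semisimple case it is a normalized entry of the $S$-matrix. We write $\Q_n$ for the $n$-th cyclotomic field.

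\begin{thmII}
Let $\CC$ be a modular category over an algebraically closed field $\k$.
\begin{enumerate}
\item[(i)] If $\chr\k>0$, then $\theta$ has finite order $N$. The kernel of the projective representation on $H^0$ is a congruence subgroup of level $N$, and $\Gamma(N)$ acts by scalars on every $H^j$.
\item[(ii)] Let $\chr\k=0$, let $N$ be the order of the semisimple part of $\theta$, and let $\rho$ be a modular representation. On each $H^j$ there are a representation $\rho_f$ of $SL_2(\Z)$ and an algebraic representation $\rho_a$ of $SL_2(\k)$ which commute and satisfy
\[
\rho(g)=\rho_f(g)\rho_a(g)\quad\text{for all }g\in SL_2(\Z).
\]
Let $n$ be the order of the semisimple part of $\rho(\ft)$ on $H^0$. Then $N\mid n\mid 12N$, the kernel of $\rho_f$ on $H^0$ is a congruence subgroup of level $n$, and $\rho_f(\Gamma(n))$ is trivial on every $H^j$.
\item[(iii)] In the setting of {\rm(ii)}, every $s_X(Y)$ lies in $\Q_N$. Let $t_Y$ be the eigenvalue of $\rho(\ft)$ on the character of $Y$. For $\sigma\in\Gal(\Q_n/\Q)$ and $Y$ simple, there is a simple $Y'$ with
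\[
\sigma(s_X(Y))=s_X(Y')\ \text{ for all }X,\qquad \sigma^2(t_Y)=t_{Y'}.
\]
\end{enumerate}
\end{thmII}

The conjecture of \cite{CKWZ} is a consequence (Corollary \ref{c:higman}). As $H^0$ has no distinguished basis in general, (iii) concerns the numbers $s_X(Y)$ and $t_Y$ rather than matrix entries. Theorem I uses McRae's recent rigidity theorem \cite{Mc2} and the sewing theorem of Gui and Zhang \cite{GZ}, while Theorem II uses neither. We do not remove the assumption that $V$ is simple and self dual.

As in \cite{SZ,NS}, we study a family of invariants indexed by pairs of integers, which for us are torus knots. Those papers use the Galois action on the eigenvalues of operators of finite order, and this gives no control over nilpotent parts. We let the absolute Galois group act on profinite braid groups instead, by the formula of Drinfeld, Ihara and Matsumoto \cite{Dr,IM}. A connection between this action and conformal field theory was proposed in \cite{De}, and it is applied to knots in \cite{Fu}. To pass to vertex operator algebras we use the two-point functions of Moore--Seiberg and Huang \cite{MS,H2}, as McRae did in \cite{Mc1}. This identifies the analytic and categorical actions up to conjugation by a unit of $\End(\id_\CC)$, a form of the comparison conjectured in \cite{GR1}.

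Section \ref{s:basics} sets up the modular representations. Section \ref{s:kernel} proves Theorem II (i) and (ii), assuming Lemma \ref{l:key}. Theorem I is proved in Section \ref{s:voa} and Theorem II (iii) in Section \ref{s:galois}. Section \ref{s:braid} contains the proof of Lemma \ref{l:key}.

\section{Basics of nonsemisimple modular categories}\label{s:basics}

\subsection{The coend}
A \emph{modular category} $\CC$ is a finite ribbon tensor category over $\k$ with trivial M\"uger center. We take it to be strict. The coend $L=\int^XX\otimes X\du$, with structure maps $i_X$, is a Hopf algebra in $\CC$ with unit $\eta$ and counit $\varepsilon$. Its Hopf pairing $\omega$ is nondegenerate \cite{Sh2}, and it has a nonzero two-sided integral $\Lambda:\1\to L$ fixed by the antipode \cite{Ly,KL}. If $P$ is a projective generator, then $i_P$ is an epimorphism.

For $z\in\End(\id_\CC)$ define $z^\flat\in\End(L)$ by $z^\flat i_X=i_X(z_X\otimes\id)$, and put $T=\theta^\flat$. The character $\ch X=i_X\coev_X\in H^0$ is additive on exact sequences, and the characters of the simple objects are linearly independent \cite{Sh1}. Encircling a strand by a loop defines the Drinfeld map $D:H^0\to\End(\id_\CC)$. It is an algebra isomorphism because $\omega$ is nondegenerate, and $D(\ch X)_Y=s_X(Y)\id_Y$ for simple $Y$.

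The eigenvalues of $\theta$ are roots of unity (Lemma A), so the integer $N$ of Theorem II is finite. Define the ring
\[
\AA=\Z/N\Z\quad\text{if }\chr\k>0,\qquad \AA=\Z/N\Z\times\k\quad\text{if }\chr\k=0 .
\]
Let $x$ be an operator such that $x^N$ is the identity in the first case, or unipotent in the second. Then $x^r$ is defined for $r\in\AA$. In characteristic zero we set $x^{(r_0,r_1)}=x_s^{r_0}\exp(r_1\log x_u)$, where $x=x_sx_u$ is the Jordan decomposition. In particular $x^r$ is defined for $r\in\Z[1/p]$ when $p$ is a prime not dividing $N$.

\subsection{Links in the solid torus}
Fix $j\ge0$. Put $H=H^0$ if $j=0$ and $H=H^0\oplus H^j$ otherwise. We regard elements of $H^j$ as morphisms $\1\to L[j]$ in the bounded derived category, which inherits the tensor product, braiding and twist of $\CC$.

Let $K$ be an oriented framed link with $r$ components in the solid torus. Join the components by bands to a fixed disc on the boundary, cut them open along the bands, and color them by $X_1,\dots,X_r$. Cutting along a meridian disc and applying the Reshetikhin--Turaev functor gives a morphism $\bigotimes_i(X_i\otimes X_i\du)\to Y\otimes Y\du$, where $Y$ records the strands through that disc. Its composite with $i_Y$ is dinatural and so defines $\Phi_K:L^{\otimes r}\to L$. For homogeneous labels $\chi_i\in H$ put
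\[
\langle K\rangle=\Phi_K\circ(\chi_1\otimes\dots\otimes\chi_r)\in H,
\]
which we declare to be zero if two labels have positive degree. We extend this multilinearly. It has the following properties.
\begin{enumerate}
\item[(K1)] $\langle K\rangle$ depends only on the isotopy class of the labeled link.
\item[(K2)] Replacing a tubular neighborhood of a component by a solid torus containing a labeled link $K'$ amounts to labeling that component by $\langle K'\rangle$. In particular, raising its framing by one replaces its label $\chi$ by $T\chi$.
\item[(K3)] A component labeled by $\ch X$ is evaluated as a ribbon colored by $X$.
\item[(K4)] The orientation of a component labeled by $\Lambda$ is irrelevant, and other components may be slid over it.
\end{enumerate}
In degree zero this is the standard calculus of \cite{Ly,KL,Vi}. The reasons apply in every degree. Properties (K2) and (K3) follow from the definition, and (K4) comes from identities in $\CC$ that do not involve the other labels.

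For (K1), view the solid torus as the complement of an unknotted axis. Then $\omega(\Phi_K\otimes\id)$ is the morphism attached to the union of $K$ and the axis. Since $\omega$ is nondegenerate, $\Phi_K$ is an isotopy invariant of the link with its bands. Two systems of bands are related by isotopies, twists, reorderings, and passages of a band through a strand, a band or the axis. Each move can be made at the foot of a band, where it inserts a twist, a braiding or the canonical coaction $L\to L\otimes L$. These are natural transformations between exact functors, so they act trivially on a morphism $\1\to L[j]$.

\subsection{Modular representations}
The group $SL_2(\Z)$ is generated by $\ft$ and $\fu=\mtx{1&0\\-1&1}$, with defining relations $\ft\fu\ft=\fu\ft\fu$ and $(\ft\fu\ft)^4=1$. Put $\fs=(\ft\fu\ft)\inv=\mtx{0&-1\\1&0}$, so that $\fu=\fs\ft\fs\inv$.

For a primitive column vector $v=(m,l)\in\Z^2$, consider the curve that winds $m$ times along the meridian and $l$ times along the longitude of a torus around the core. We frame it by that torus, and orient the meridian so that a positive full twist takes $v$ to $\ft v$. For $\chi\in H$ define $O_v(\chi)\in\End(H)$ by letting $O_v(\chi)\psi$ be the invariant of this curve, labeled by $\chi$, together with the core, labeled by $\psi$. By (K2), products of these operators are given by curves on nested tori. Put
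\[
A(\chi)=O_{(0,1)}(\chi),\quad B(\chi)=O_{(1,0)}(\chi),\quad \A=A(H),\quad \B=B(H).
\]
Thus $A(\chi)$ is multiplication by $\chi$ in the commutative algebra $H$ with unit $\eta$. For $\chi\in H^0$ we have $B(\chi)=D(\chi)^\flat$ and $B(\chi)\eta=\varepsilon(\chi)\eta$.

Sliding all strands off a meridian of framing $-1$ labeled by $\Lambda$ gives $D(T\inv\Lambda)=\Delta\theta$, where $\Delta=\varepsilon(T\inv\Lambda)$. Hence $\Delta\ne0$ and $T\inv\Lambda$ is a unit of $H^0$. On $H$ we have $T=\Delta\inv B(T\inv\Lambda)$, and we define $U=\Delta\inv A(T\inv\Lambda)$. Sliding a curve across a $\Lambda$-labeled curve of framing $-1$ on a neighboring torus performs a Dehn twist, so
\begin{equation}\label{eq:dehn}
TO_v(\chi)T\inv=O_{\ft v}(\chi),\qquad UO_v(\chi)U\inv=O_{\fu v}(\chi).
\end{equation}
As $\fu\ft(0,1)=(1,0)$, it follows that $UTU=TUT$. Call this operator $\Sigma$. Conjugation by $\Sigma$ takes $A(\chi)$ to $B(\chi)$ and $U$ to $T$, and it interchanges $\A$ and $\B$.

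\begin{lem}\label{l:scalar}
A degree preserving operator on $H$ that commutes with $\A$ and $\B$ is a scalar.
\end{lem}
\begin{proof}
Such an operator $M$ equals $A(M\eta)$. Likewise $\Sigma\inv M\Sigma=A(\xi)$ for some $\xi\in H^0$. Then $M=B(\xi)$, so $M\eta=\varepsilon(\xi)\eta$.
\end{proof}

By \eqref{eq:dehn} and the lemma, $\Sigma^4$ is a scalar. So $\ft\mapsto T$, $\fu\mapsto U$ defines $\orho:SL_2(\Z)\to PGL(H)$, with
\begin{equation}\label{eq:equiv}
\orho(g)O_v(\chi)\orho(g)\inv=O_{gv}(\chi).
\end{equation}
Since $\Lambda$ is an integral, $\Sigma\eta=\Delta\inv U\Lambda=\Delta\inv\Lambda$. Therefore $\Sigma\chi=\Delta\inv B(\chi)\Lambda$, which is Lyubashenko's Fourier transform. Up to orientation conventions, $\orho$ is thus the representation of \cite{Ly} on $H^0$ and of \cite{LMSS} on $H^j$. The same formula shows that $\End(\id_\CC)$ acts faithfully on $H^0$. The modular representations are given by $\rho(\ft)=xT$ and $\rho(\fu)=xU$, where $x^{12}\Sigma^4=\id$.

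\section{Kernels of modular representations}\label{s:kernel}

The following lemma is proved in Section \ref{s:braid}. When $p$ divides $q-1$ it is a case of \eqref{eq:dehn}.

\begin{lem}\label{l:key}
For all but finitely many primes $p$, for all integers $q$ prime to $p$ and all $\chi\in H$,
\[
O_{(q,p)}(\chi)=T^{(q-1)/p}\,O_{(1,p)}(\chi)\,T^{-(q-1)/p}.
\]
\end{lem}

For $m\in\AA$ and $l\in\AA^\times$ set
\[
\Psi_\chi(m,l)=T^{(m-1)/l}\,U^{-l}B(\chi)U^{l}\,T^{-(m-1)/l}.
\]

\begin{prop}\label{p:formula}
If $(m,l)\in\Z^2$ is primitive and $l$ is a unit in $\AA$, then $O_{(m,l)}(\chi)=\Psi_\chi(m,l)$.
\end{prop}
\begin{proof}
Replacing $m$ by $m+l$ conjugates both sides by $T$, so we may assume $m\ne0$. As $\gcd(l,Nm)=1$, Dirichlet's theorem gives infinitely many $h\in\Z$ for which $p=l+Nmh$ is a prime satisfying Lemma \ref{l:key}. Since $O_{(1,p)}(\chi)=U^{-p}B(\chi)U^p$, for these $h$ we get
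\[
O_{(m,l)}(\chi)=U^{Nh}O_{(m,p)}(\chi)U^{-Nh}=U^{Nh}\Psi_\chi(m,l+Nmh)U^{-Nh}.
\]
In positive characteristic the right side is $\Psi_\chi(m,l)$. In characteristic zero it is a rational function of $h$, regular at $h=0$, which takes one value infinitely often. It is therefore constant, and we may put $h=0$.
\end{proof}

\begin{thm}\label{t:ext}
The representation $\orho$ factors through a homomorphism of algebraic groups $SL_2(\AA)\to PGL(H)$.
\end{thm}
\begin{proof}
Write $g=\mtx{*&m\\ *&l}$. If $g\in SL_2(\Z)$ and $l$ is a unit in $\AA$, then \eqref{eq:equiv} and Proposition \ref{p:formula} show that $M=\orho(g)$ satisfies
\begin{equation}\label{eq:graph}
MA(\chi)M\inv=\Psi_\chi(m,l)\quad\text{for all }\chi\in H.
\end{equation}
In particular $\Psi_\chi(0,1)=A(\chi)$.

In positive characteristic it follows that $\orho(\Gamma(N))$ centralizes $\A$. Being normalized by $\Sigma$, it also centralizes $\B$. It is trivial by Lemma \ref{l:scalar}.

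In characteristic zero, let $G$ be the Zariski closure of the image of $SL_2(\Z)$ in $SL_2(\AA)\times PGL(H)$. Its elements preserve the grading of $H$. The projection $G\to SL_2(\AA)=SL_2(\Z/N\Z)\times SL_2(\k)$ is onto, because $\Gamma(N)$ is dense in $SL_2(\k)$. Both sides of \eqref{eq:graph} are regular on the open set of pairs $(g,M)\in G$ with $l\in\AA^\times$. The image of $SL_2(\Z)$ meets this set in a dense subset, so \eqref{eq:graph} holds on all of it. Hence the kernel of the projection centralizes $\A$. It is normal in $G$, so it is trivial as before. A bijective homomorphism of algebraic groups in characteristic zero is an isomorphism, and the theorem follows.
\end{proof}

We use two facts from \cite[Theorem 2.3 and Appendix]{DLN}. The level of a normal congruence subgroup equals the order of $\ft$ in the quotient. If a projective representation in characteristic zero has a congruence kernel of level $N$, then every lifting has a congruence kernel whose level $n$ satisfies $N\mid n\mid12N$.

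\begin{proof}[\bf Proof of Theorem II (i) and (ii)]
We have $T\eta=\eta$, and $\End(\id_\CC)$ acts faithfully on $H^0$. So the projective order of $T$ on $H^0$, or of $T_s$ in characteristic zero, is $N$. With Theorem \ref{t:ext} this proves (i).

For (ii), the restriction of the homomorphism in Theorem \ref{t:ext} to the simply connected group $SL_2(\k)$ lifts to an algebraic representation $\rho_a$. Jordan decompositions are preserved, so $\rho_a(\ft)=T_u$ and $\rho_a(\fu)=U_u$. In particular $\rho_a$ preserves degrees. Put $\rho_f(g)=\rho(g)\rho_a(g)\inv$. This operator commutes with $\rho_a$ up to a character of $SL_2(\k)$, hence exactly. So $\rho_f$ is a representation with $\rho_f(\ft)=xT_s$, and it lifts a projective representation of level $N$.

Every eigenvalue of $T$ on $H$ is the twist of a simple object $Y$, and it occurs on $\ch Y\in H^0$. So $xT_s$ has order $n$ on both $H$ and $H^0$. The two facts above finish the proof.
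\end{proof}

In characteristic zero we can therefore write
\begin{equation}\label{eq:decomp}
H^j=\bigoplus_{m=0}^rE_{j,m}\otimes\Sym^m(\k^2),
\end{equation}
where $\Gamma(n)$ acts trivially on each $E_{j,m}$, and $r$ is least with $(\theta_u-\id)^{r+1}=0$. By faithfulness, $E_{0,r}\ne0$.

The Higman ideal corresponds to the span in $H^0$ of the characters of projective objects. It is stable under $SL_2(\Z)$ \cite[Theorem 1.4]{GR2}. We can now prove \cite[Conj.~5.3.4]{CKWZ}.

\begin{cor}\label{c:higman}
Let $\chr\k=0$. The restriction of $T$ to the Higman ideal has order $N$, and the projective representation on this ideal has a congruence kernel of level $N$.
\end{cor}
\begin{proof}
The character of the projective cover of a simple object $Y$ is nonzero, and $T$ acts on it by the twist of $Y$. So $T$ is diagonalizable on the Higman ideal, with order and projective order $N$. Thus $T_u$ and its conjugate $U_u$ act trivially there, and $\rho=\rho_f$ on this subspace.
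\end{proof}

\section{Trace functions of $C_2$-cofinite vertex operator algebras}\label{s:voa}

\subsection{Preliminaries}
Let $V$ be as in Theorem I, and let $\CC$ be the category of grading-restricted generalized $V$-modules. Write $\Y_f$ for the intertwining operator given by a morphism $f$ out of a tensor product, and $\Y$ when $f$ is the identity. Let $\mathcal U(x)=x^{L(0)}\mathcal U(1)$ be the change of coordinates of \cite{H1}; the operator $\mathcal U(1)$ maps $V_k$ onto $V_{[k]}$. Abbreviate $\Y_f(\mathcal U(e^{2\pi iz})w,e^{2\pi iz})$ to $\Y_f\{w,z\}$. For $f:W\boxtimes M\to M$ the function
\[
F_f(w,\tau)=\tr_M\Y_f\{w,z\}q^{L(0)-\bc/24}
\]
is independent of $z$. We need four known results.

\smallskip
(V1) The category $\CC$ is modular, with twist $e^{2\pi iL(0)}$ \cite[Theorem 4.5]{Mc2}.

\smallskip
(V2) \cite{Fi,H3} Let $\TT(W)$ be the space of genus one conformal blocks with one insertion from $W$. Its elements are holomorphic families $F(\cdot,\tau)$ of conformal blocks on $\C/(\Z+\Z\tau)$. They satisfy a differential equation that expresses $\partial_\tau F(w,\tau)$ through values of $F(\cdot,\tau)$, so $F$ is determined by $F(\cdot,i)$. They vanish on $L(-1)W$. The space $\TT(W)$ contains every $F_f$, and it is stable under $\tau\mapsto\tau+1$ and under
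\[
(SF)(w,\tau)=F(\tau^{-L(0)}w,-1/\tau).
\]

(V3) \cite{GZ} Let $\mathbb E=\int_MM\otimes M'$, an end in the category of $V\otimes V$-modules. For each $\tau$, sewing is an isomorphism from the conformal blocks on the sphere, with $W$ at $1$ and $\mathbb E$ at $(0,\infty)$, onto the conformal blocks on the torus with insertion $W$. A block that factors through $M\otimes M'$ is an intertwining operator, and it is sent to its $q$-trace.

\smallskip
(V4) \cite{H1,Fi,Mc1} For $f:W_1\boxtimes W_2\boxtimes M\to M$ the series
\[
G_f(w_1,w_2;u,\tau)=\tr_M\Y_f\{w_1,z_1\}\Y\{w_2,z_2\}q^{L(0)-\bc/24},\qquad u=z_1-z_2,
\]
converges to a holomorphic function on the strip $-\operatorname{Im}\tau<\operatorname{Im}u<0$. For small $u$ in the strip it equals $F_f(\Y(w_1,u)w_2,\tau)$, for a branch of $\log u$ that does not depend on $f$.

\smallskip
For $f:W\boxtimes M\to M$ put $[f]=i_M(f\boxtimes\id)(\id\boxtimes\coev_M)\in\Hom(W,L)$. If $W$ is projective, every morphism $W\to L$ has this form.

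\begin{lem}\label{l:blocks}
For projective $W$, the rule $[f]\mapsto F_f$ is a natural isomorphism $\Hom(W,L)\to\TT(W)$.
\end{lem}
\begin{proof}
The category of $V\otimes V$-modules is the Deligne square of $\CC$ \cite{Mc3}. The blocks on the sphere in (V3) form a left exact contravariant functor of the module placed at $(0,\infty)$. Its value on $M_1\otimes M_2'$ is
\[
\Hom(W\boxtimes M_1,M_2)=\Hom(W,M_2\boxtimes M_1\du),
\]
which is exact in $M_1$ and $M_2$. So the functor is exact. It takes the finite limit $\mathbb E$ to $\int^M\Hom(W,M\boxtimes M\du)=\Hom(W,L)$. By (V3), the map $[f]\mapsto F_f(\cdot,\tau)$ is well defined and bijective onto the torus blocks for every $\tau$. Now apply (V2).
\end{proof}

We identify the two spaces. As $S$ is natural in $W$, it is induced by an automorphism of $L$, again denoted by $S$. The shift $\tau\mapsto\tau+1$ is induced by $xT$, where $x=e^{-2\pi i\bc/24}$. A projective presentation of $V$ identifies $\TT(V)$ with $H^0=\Hom(V,L)$. Under this identification $\ch M^i$ is the function $(v,\tau)\mapsto Z_i(\mathcal U(1)v,\tau)$.

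For $g=\mtx{a&b\\c&d}$ and $F\in\TT(V)$, put $(F|g)(v,\tau)=F((c\tau+d)^{-L(0)}v,g\tau)$ and $g^\dagger=\mtx{d&b\\c&a}$. The map $g\mapsto g^\dagger$ is an anti-automorphism fixing $\fs$ and $\ft$. So $\rho_V(g)F=F|g^\dagger$ defines a representation on $H^0$ with $\rho_V(\fs)=S$ and $\rho_V(\ft)=xT$. In the rest of this section $H=H^0$.

\subsection{Comparison of the two actions}

\begin{prop}\label{p:swap}
We have $S\B S\inv=\A$.
\end{prop}
\begin{proof}
Let $W_1,W_2$ be projective and let $F=[f]\in\Hom(W_1\boxtimes W_2,L)$. By (V4), $G_f$ depends only on $F$, and we denote it by $G_F$. It determines $F$, even at $\tau=i$, since the coefficients of $\Y(w_1,u)w_2$ span $W_1\boxtimes W_2$. The $L(0)$-conjugation formula and the cyclicity of the trace give
\begin{align}
G_F(w_1,w_2;u+1,\tau)&=G_{\mathsf MF}(w_1,w_2;u,\tau),\label{eq:M}\\
G_F(w_1,w_2;u,\tau)&=G_{\mathsf RF}(w_2,w_1;-\tau-u,\tau),\label{eq:R}
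\end{align}
where
\[
\mathsf M[f]=[\theta_Mf(\id\boxtimes\theta_{W_2\boxtimes M}\inv)],\qquad \mathsf R[f]=[\id_{W_2}\boxtimes f].
\]
In particular $\mathsf M$ and $\mathsf R$ are well defined. The operator $\mathsf M$ is invertible. It commutes with $z^\flat$ for $z\in\End(\id_\CC)$, because $z^\flat[f]=[z_Mf]$.

Take $\tau=i$ and write $\hat w=i^{-L(0)}w$. A change of branch in $\Y(w_1,u)w_2$ amounts to applying a power of the double braiding. So there is such a power $\kappa_1$, independent of $F$, with
\[
G_{SF}(w_1,w_2;u,i)=G_{F\kappa_1}(\hat w_1,\hat w_2;u/i,i)
\]
on the square $0<\operatorname{Re}u<1$, $-1<\operatorname{Im}u<0$. Indeed, both sides are holomorphic on the square, and they agree near $u=0$ by (V4) and the definition of $S$. Now put $u=-i+v$ with $v$ small. By \eqref{eq:R} and \eqref{eq:M},
\[
G_{\mathsf RSF}(w_2,w_1;-v,i)=G_{\mathsf M\inv(F\kappa_1)}(\hat w_1,\hat w_2;v/i,i).
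\]
Expand both sides at $v=0$ by (V4). Using the skew-symmetry of $\Y$ and the vanishing of blocks on the image of $L(-1)$, we obtain
\[
\mathsf RSF=\bigl(S\mathsf M\inv(F\kappa_1)\bigr)\kappa_2,
\]
where $\kappa_2:W_2\boxtimes W_1\to W_1\boxtimes W_2$ is built from braidings and is independent of $F$. It follows that $\Theta=Sz^\flat S\inv\in\End(L)$ commutes with $\mathsf R$.

Define $\mu_W:W\boxtimes L\boxtimes W\du\to L$ by $\mu_W(\id\boxtimes i_M\boxtimes\id)=i_{W\boxtimes M}$. Let $F^\sharp:W_1\to L\boxtimes W_2\du$ correspond to $F$ under duality. Then $\mathsf RF=\mu_{W_2}(\id\boxtimes F^\sharp)$. Choosing $W_1$ and $F$ so that $F^\sharp$ is an epimorphism, we find
\[
\Theta\mu_W=\mu_W(\id\boxtimes\Theta\boxtimes\id)
\]
for every projective $W$. Composing with $\id\boxtimes\eta\boxtimes\id$ gives $\Theta i_W=\mu_W(\id\boxtimes\Theta\eta\boxtimes\id)$. This says that $\Theta$ is multiplication by $\Theta\eta$. So $S\B S\inv\subseteq\A$, and the two algebras have the same dimension.
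\end{proof}

\begin{thm}\label{t:compare}
There is a unit $y\in\B$ such that $y\rho_Vy\inv$ is a modular representation of $\CC$.
\end{thm}
\begin{proof}
Put $U'=STS\inv\in\A$, so that $\rho_V(\fu)=xU'$. Then $U'TU'=TU'T$, and this operator is a multiple of $S\inv$. By Proposition \ref{p:swap}, conjugation by $U'T$ takes $\A$ to $\B$. The same is true of $UT$. Hence $e=U'U\inv\in\A$ normalizes $\B$, and $y=eTe\inv T\inv$ lies in $\B$. Using $Te=y\inv eT$ and $TUT=UTU$, we compute
\[
U'TU'=eUy\inv e\,TU,\qquad TU'T=y\inv eU\,TU .
\]
Since $e$ commutes with $U$, it follows that $U'y\inv=y\inv U$. So $y\rho_Vy\inv$ sends $\ft$ to $xT$ and $\fu$ to $xU$.
\end{proof}

\subsection{The quasimodularity theorem}
A holomorphic function $f$ is a \emph{weakly holomorphic quasimodular form} of weight $k$ and depth at most $m$ on $\Gamma(n)$ if there are holomorphic functions $\phi_0,\dots,\phi_m$, of at most exponential growth at the cusps, such that
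\[
(c\tau+d)^{-k}f(g\tau)=\sum_{h=0}^m\phi_h(\tau)\Bigl(\frac c{c\tau+d}\Bigr)^h\quad\text{for all }g=\mtx{a&b\\c&d}\in\Gamma(n).
\]

\begin{proof}[\bf Proof of Theorem I]
The eigenvalues of $xT$ are the numbers $e^{2\pi i(\lambda_i-\bc/24)}$, and $\log\theta_u$ is $2\pi i$ times the nilpotent part of $L(0)$. So (i) follows from Theorem \ref{t:compare}, Theorem II (ii) and \eqref{eq:decomp}.

For (ii), let $F_m$ be the component of $\ch M^i$ in $E_m\otimes\Sym^m(\C^2)$. Since $T_u$ fixes $\ch M^i$, we have $F_m=\xi\otimes e_1^m$ for some $\xi\in E_m$, where $e_1,e_2$ is the standard basis of $\C^2$. For $g\in\Gamma(n)$ we get
\[
F_m|g=\rho_V(g^\dagger)F_m=\xi\otimes(de_1+ce_2)^m .
\]
Substitute $de_1+ce_2=(c\tau+d)e_1+c(e_2-\tau e_1)$ and evaluate at $v'=\mathcal U(1)\inv v\in V_k$. Then $f_m(\tau)=F_m(v',\tau)$ satisfies the displayed identity in weight $k+m$, with
\[
\phi_h(\tau)=\binom mh\bigl(\xi\otimes e_1^{m-h}(e_2-\tau e_1)^h\bigr)(v',\tau).
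\]
By Lemma \ref{l:blocks}, each function $F(v',\tau)$ with $F\in\TT(V)$ is a polynomial in $\tau$ whose coefficients are Laurent series in $q^{1/n}$. As $\TT(V)$ is stable under $SL_2(\Z)$, the growth condition holds at every cusp. Finally, $Z_i(v,\tau)=\sum_mf_m(\tau)$.
\end{proof}

\section{Galois symmetry}\label{s:galois}

In this section $\chr\k=0$ and $H=H^0$. Let $\mathcal K\subseteq H^0$ be the span of the characters, with the simple characters as a basis. The operator $T_u$ fixes $\mathcal K$ pointwise.

Let $\beta_1,\dots,\beta_l$ be the Artin generators of the braid group $\mathrm{Br}_{l+1}$, whose strands we number $0,\dots,l$. Put
\[
\delta_l=\beta_1^2\beta_2\cdots\beta_l .
\]
Up to conjugacy, this braid rotates $l$ points through the angle $2\pi/l$ about strand $0$, and $\delta_l^l$ is the full twist. For $m$ prime to $l$, the closure of $\delta_l^m$ consists of the core and the curve $(m,l)$. The blackboard framing of this curve is $m(l-1)$, which is $m$ less than its torus framing.

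\begin{proof}[\bf Proof of Theorem II (iii)]
We may assume that $X$ is simple, with twist scalar $\theta_X$. For $l\ge1$, let $Y_\lambda$ be the generalized $\lambda$-eigenobject of $\theta_X\delta_l$ on $Y\otimes X^{\otimes l}$. The $l$-th power of this morphism is $\theta_Y\inv\theta_{Y\otimes X^{\otimes l}}$, so only $lN$-th roots of unity $\lambda$ occur. By (K3),
\begin{equation}\label{eq:eigen}
O_{(m,l)}(\ch X)\ch Y=\sum_\lambda\lambda^m\ch Y_\lambda .
\end{equation}

Extend $\sigma$ to the maximal cyclotomic field, and suppose that it raises $n$-th roots of unity to the power $d$. Let $h_d=\mtx{d&0\\0&d\inv}\in SL_2(\Z/n\Z)$. The operator
\[
P_d(y)=U_u^{-y}\,\rho_f(h_d)B(\ch X)\rho_f(h_d)\inv\,U_u^{y}
\]
is a polynomial in $y\in\k$. Let $l$ be a positive multiple of $N$, and choose an integer $m$ such that $\sigma$ raises $ln$-th roots of unity to the power $m$. The element $(h_d,\ft^{(m-1)/l}\fu^{-l})$ of $SL_2(\AA)$ has first column $(m,l)$. Two elements with the same first column differ on the right by some $\ft^r$ with $r\in\AA$, and $T^r$ commutes with $\B$. So \eqref{eq:equiv} and Theorem \ref{t:ext} give
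\[
O_{(m,l)}(\ch X)=T_u^{(m-1)/l}P_d(l)T_u^{-(m-1)/l}.
\]
Thus $P_d(l)$ agrees with $O_{(m,l)}(\ch X)$ on $\mathcal K$, and likewise $P_1(l)$ agrees with $O_{(1,l)}(\ch X)$. By \eqref{eq:eigen}, their matrices on $\mathcal K$ are cyclotomic and satisfy $P_d(l)=\sigma(P_1(l))$. Polynomial interpolation extends this to $l=0$. Hence $s_X(Y)$ is cyclotomic, and
\[
\rho_f(h_d)B(\ch X)\rho_f(h_d)\inv\ch Y=\sigma(s_X(Y))\ch Y .
\]
The left side depends only on $d$ modulo $N$, so $s_X(Y)\in\Q_N$.

The vector $\rho_f(h_d)\inv\ch Y$ is an eigenvector of each $B(\ch X)$, with eigenvalue $\sigma(s_X(Y))$. Since $h_d\ft h_d\inv=\ft^{d^2}$, it is also an eigenvector of $xT_s$, with eigenvalue $\sigma^2(t_Y)$. These operators lie in the commutative algebra $\B\cong\End(\id_\CC)$, so their joint eigenspace contains an eigenvector of $\B$. Every character of $\End(\id_\CC)$ is evaluation at a simple object, and this provides $Y'$.
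\end{proof}

\begin{cor}
Every ring homomorphism from the Grothendieck ring of $\CC$ to $\k$ takes values in $\Q_N$. In particular, the Frobenius--Perron dimensions of $\CC$ lie in $\Q_N$.
\end{cor}
\begin{proof}
Such a homomorphism extends from $\mathcal K$ to the finite-dimensional commutative algebra $H^0\cong\End(\id_\CC)$. It is therefore of the form $X\mapsto s_X(Y)$.
\end{proof}

\section{Galois symmetry of torus knots}\label{s:braid}

This section proves Lemma \ref{l:key} and uses no result of Sections \ref{s:kernel}--\ref{s:galois}. For an odd prime $p$, write $\delta=\beta_1^2\beta_2\cdots\beta_p\in\mathrm{Br}_{p+1}$ as above, and let $z=\delta^p$ be the full twist. Let $\mathrm{Br}'$ be the subgroup of braids whose permutation fixes $0$. Put $y_1=1$ and $y_i=\beta_{i-1}\cdots\beta_2\beta_1^2\beta_2\cdots\beta_{i-1}$.

\subsection{Finite quotients of braid groups}

\begin{prop}\label{p:conj}
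Let $\varphi$ be a homomorphism from $\mathrm{Br}_{p+1}$ to a finite group. Suppose that for each $i$ the group generated by $\varphi(y_i)$ and $\varphi(\beta_i^2)$ has order prime to $p$. Let $e$ be an integer prime to $p$ which is congruent to $1$ modulo the prime-to-$p$ part of the order of $\varphi(\delta)$. Then $\varphi(\delta^e)=\varphi(u\delta u\inv)$ for some $u\in\mathrm{Br}'$.
\end{prop}
\begin{proof}
The hypotheses are unchanged if we enlarge $\varphi$ so that it also records the permutation of a braid. We do so, and extend $\varphi$ to the profinite completion $\widehat{\mathrm{Br}}_{p+1}$.

This completion is the geometric fundamental group of the $\Q$-variety of monic squarefree polynomials of degree $p+1$. For a suitable tangential base point, $\sigma\in\Gal(\overline\Q/\Q)$ acts on it by \cite{Dr,IM}
\begin{equation}\label{eq:IM}
\sigma(\beta_i)=f_\sigma(y_i,\beta_i^2)\inv\,\beta_i^{\kappa(\sigma)}\,f_\sigma(y_i,\beta_i^2).
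\end{equation}
Here $\kappa$ is the cyclotomic character. The element $f_\sigma$ of the free profinite group on two letters describes the action of $\sigma$ on the straight path between the tangential base points at $0$ and $1$ of $\mathbb P^1\setminus\{0,1,\infty\}$.

Take $\sigma$ in an inertia group at $p$. Then $f_\sigma$ is trivial in every finite quotient of order prime to $p$. Indeed, the corresponding Galois cover has a model over the Witt ring of $\overline{\mathbb F}_p$ which is \'etale away from the sections $0,1,\infty$ and tame along them \cite[XIII.2]{SGA}. By Abhyankar's lemma, its points over the two tangential base points are Puiseux series with coefficients in that ring. So $\sigma$ fixes these points, and it acts trivially on the bijection between the two fibers given by the path.

The component of $\kappa(\sigma)$ at each prime other than $p$ is $1$, while its component in $\Z_p^\times$ can be prescribed. As $p$ is odd, $\varphi(\beta_i)$ has order prime to $p$. So \eqref{eq:IM} gives $\varphi\circ\sigma=\varphi$. We choose $\sigma$ with $\kappa(\sigma)\equiv e$ modulo the order of $\varphi(\delta)$.

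The morphism $t\mapsto X^{p+1}-tX$ from $\mathbb G_m$ to the variety of polynomials is defined over $\Q$, and it takes the standard loop to a conjugate of $\delta$. The Galois group acts on that loop through $\kappa$. Hence $\sigma(\delta)$ is conjugate to $\delta^{\kappa(\sigma)}$, as in the usual branch cycle argument. Applying $\varphi$, we get $\varphi(\delta^e)=\varphi(u\delta u\inv)$ for some braid $u$. The permutations of $\delta$ and $\delta^e$ have $0$ as their only fixed point, so $u\in\mathrm{Br}'$.
\end{proof}

\subsection{Braids acting on a projective generator}
Let $P$ be the direct sum of the indecomposable projective objects $P_i$ of $\CC$. We use the same symbol for a braid and for its image in $\End(P^{\otimes(p+1)})$. There
\[
z=\theta_{P^{\otimes(p+1)}}(\theta_P\inv)^{\otimes(p+1)},
\]
so $z^r$ is defined for $r\in\AA$. Let $\mathcal S\subseteq\mathrm{Br}'$ be the set of braids whose permutation is a $p$-cycle. Let $\mathcal M$ be the $\k$-span of the endomorphisms $\beta-u\beta u\inv$, for $\beta\in\mathcal S$ and $u\in\mathrm{Br}'$.

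\begin{prop}\label{p:span}
For all but finitely many primes $p$ and all $q$ prime to $p$, we have $\delta^qz^{(1-q)/p}-\delta\in\mathcal M$.
\end{prop}
\begin{proof}
Choose bases of the spaces $\Hom(P_i,P_j)$ and decompositions of the objects $P_i\otimes P_j$ into indecomposables. The identities, composition, tensor product, associator and braiding of the category of projective objects, together with the inverses of the last two, are then given by finitely many structure constants. These generate a subring $R\subseteq\k$, and they define a braided $R$-form of that category, without unit. Its objects are finite sums of the $P_i$, and its morphism modules are free of finite rank.

Fix a maximal ideal $\fm$ of $R$. Its residue field is finite, of characteristic $\ell$ say. Let $\Gamma_t$ be the finite automorphism group of $P^{\otimes3}$ over $R/\fm^t$. The kernel of $\Gamma_t\to\Gamma_1$ is an $\ell$-group. Let $p$ be any prime not dividing $2\ell N|\Gamma_1|$, and let $\varphi_t$ be the action of $\mathrm{Br}_{p+1}$ on $P^{\otimes(p+1)}$ over $R/\fm^t$.

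For $i\ge2$, the braids $y_i$ and $\beta_i^2$ act as the two double braidings of $P^{\otimes(i-1)}\otimes P\otimes P$, tensored with an identity. The object $P^{\otimes(i-1)}$ is a summand of a sum of copies of $P$. By naturality, every relation between the two double braidings in $\Gamma_t$ also holds between $\varphi_t(y_i)$ and $\varphi_t(\beta_i^2)$. So these generate a subquotient of $\Gamma_t$, as does $\varphi_t(\beta_1^2)$. Thus $\varphi_t$ satisfies the hypothesis of Proposition \ref{p:conj}. Moreover $z^N$ is unipotent, so the order of $\varphi_t(z)$ divides $N$ times a power of $\ell$.

Put $r=(1-q)/p$, and choose an integer $r_0\equiv r$ modulo $N$. In either characteristic,
\[
z^r=z^{r_0}\sum_{h\ge0}\binom{(r-r_0)/N}{h}(z^N-1)^h .
\]
This is a finite sum whose coefficients lie in $\Z[1/p]$ and depend $\ell$-adically continuously on $r$. So $z^r$ lies in the endomorphism module $\mathcal E$ of $P^{\otimes(p+1)}$ over the local ring $R_\fm$. If the integer $r'$ is congruent to $r$ modulo $N\ell^s$ with $s$ large, then $z^{r'}\equiv z^r$ modulo $\fm^t\mathcal E$.

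The integer $e=q+pr'$ is prime to $p$ and congruent to $1$ modulo $N\ell^s$, and $\delta^e=\delta^qz^{r'}$. Proposition \ref{p:conj} now shows that
\[
\delta^qz^r-\delta\in\mathcal M_0+\fm^t\mathcal E,
\]
where $\mathcal M_0$ is the $R_\fm$-span of the generators of $\mathcal M$. This holds for every $t$. By Krull's intersection theorem, $\delta^qz^r-\delta\in\mathcal M_0$.
\end{proof}

\subsection{Proof of Lemma \ref{l:key}}
Let $p$ be as in Proposition \ref{p:span}, and fix $\chi,\psi\in H$. The closure of $\beta\in\mathcal S$ in the solid torus has two components. Give them the blackboard framing, label the closure of strand $0$ by $\psi$, and label the other by $\chi$. Let $\langle\beta\rangle\in H$ be the resulting invariant. By (K1), it is unchanged under conjugation by $\mathrm{Br}'$.

Attach the bands to strands $0$ and $1$ just below the braid. The composite of $\Phi_K$ with the epimorphism $i_P\otimes i_P$ is then a fixed diagram with one coupon, which contains $\beta\in\End(P^{\otimes(p+1)})$. So $\beta\mapsto\langle\beta\rangle$ extends to a linear map on the span of $\mathcal S$ in $\End(P^{\otimes(p+1)})$, and this map vanishes on $\mathcal M$.

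For $e$ prime to $p$, the closure of $\delta^e$ is the core together with the curve $(e,p)$, whose blackboard framing is $e$ less than its torus framing. Hence $\langle\delta^e\rangle=O_{(e,p)}(T^{-e}\chi)\psi$. With \eqref{eq:dehn}, this gives
\[
\langle\delta^qz^r\rangle=T^r\,O_{(q,p)}(T^{-q-pr}\chi)\,T^{-r}\psi
\]
for all integers $r$. On each residue class of $r$ modulo $N$, both sides are constant in positive characteristic and polynomial in characteristic zero. So the equality holds for all $r\in\Z[1/p]$. For $r=(1-q)/p$, Proposition \ref{p:span} yields
\[
T^{(1-q)/p}\,O_{(q,p)}(T\inv\chi)\,T^{(q-1)/p}\psi=\langle\delta\rangle=O_{(1,p)}(T\inv\chi)\psi .
\]
Since $\chi$ and $\psi$ are arbitrary, the lemma is proved. \qed

\section*{Appendix}

The next lemma is Vafa's theorem, which Etingof \cite{Et} extended to finite categories over $\C$. We include the determinant argument in a form that covers every characteristic.

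\begin{lemA}
The twist of each simple object of $\CC$ is a root of unity.
\end{lemA}
\begin{proof}
Write $d_X$ for the Frobenius--Perron dimension of $X$, and let $P_i$ be the projective cover of the simple object $X_i$. Fix a homomorphism $h:\k^\times\to\mathbb R$. For an automorphism $f$ of $X$ with generalized eigenobjects $X_\lambda$, put
\[
\nu(f)=\sum_id_{X_i}\,h\bigl(\det(f|\Hom(P_i,X))\bigr)=\sum_\lambda h(\lambda)\,d_{X_\lambda}.
\]
Then $\nu$ is a homomorphism on $\Aut(X)$, it is invariant under conjugation by isomorphisms, and $\nu(f\otimes\id_Y)=\nu(\id_Y\otimes f)=\nu(f)d_Y$.

The function $F(X)=\nu(\theta_X)$ extends linearly to the real Grothendieck ring. The value of $\nu$ on the double braiding is $b(X,Y)=F(XY)-F(X)d_Y-d_XF(Y)$. The hexagon axioms give $b(X,YZ)=b(X,Y)d_Z+d_Yb(X,Z)$. The regular element $Z=\sum_id_{X_i}P_i$ satisfies $YZ=d_YZ$ for all $Y$, so substituting it gives $b=0$. Then $0=b(X,Z)=-F(X)d_Z$. Thus every $h$ vanishes on the twist of every simple object, and these twists have finite order.
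\end{proof}

\end{document}
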